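\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newcommand{\Remark}{\medskip\noindent{\em Remark.} }
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\hks}{h_{\rm KS}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\begin{center}
{\Large\bf Expansions for damped wave equations\\ beyond the minimal average of the damping}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip\noindent
{\bf Abstract}: Under geometric control, the damped wave propagator on a compact manifold has an eigenmode expansion in a strip whose width is the minimal average $\min_\mu\int a\,d\mu$ of the damping over the invariant measures of the geodesic flow. For manifolds of any dimension which are Anosov or have no focal points, we obtain the expansion, with no control assumption, in a strip of width
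$$\min_\mu\Big(\int a\,d\mu+\big(\tfrac12\chi(\mu)-\hks(\mu)\big)_+\Big),$$
where $\chi$ is the sum of the positive Lyapunov exponents and $\hks$ is the entropy. On an Anosov manifold this strip is strictly wider for an open dense set of dampings. An example shows that the formula fails on general compact manifolds. The same argument gives the bound $\hks\geq\chi/2$ for semiclassical measures, conjectured by Anantharaman and Nonnenmacher.

\section{Introduction and statement of results}

This paper is concerned with the width of the spectral strip in which damped waves can be expanded in eigenmodes. We first fix the notation, which follows Hitrik~\cite{Hi}.

Let $M$ be a smooth compact connected Riemannian manifold without boundary, of dimension $n\geq2$. By a damping we mean a function $0\leq a\in C^\infty(M)$ which does not vanish identically. With $D_t=\partial_t/i$, the damped wave equation is
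\begin{equation}\label{dwe}
(-D_t^2-\Delta+2ia(x)D_t)u=0 .
\end{equation}
The pair $(u,D_tu)$ evolves in the spaces $\cH^s=H^{s+1}\times H^s$ under the group $e^{it\A}$, where
$$\A=\begin{pmatrix}0&1\\-\Delta&2ia\end{pmatrix}.$$
The spectrum of $\A$ is discrete. Its points, the eigenfrequencies, are the poles of
$$R(\tau)=P(\tau)^{-1},\qquad P(\tau)=-\Delta+2i\tau a-\tau^2 .$$
They satisfy $0\leq\Im\tau\leq2\|a\|_\infty$, and the only real one is $\tau=0$. The propagator $U(t)$ sends $f$ to the first component of $e^{it\A}(0,f)$. The part of $U(t)$ coming from the spectral projection at $\tau$ has the form $e^{it\tau}p_\tau(t)$, where $p_\tau$ is a polynomial whose coefficients are smoothing operators of finite rank. In particular $p_0f=i\int f/\int2a$.

Let $\varphi^t$ be the unit speed geodesic flow on $SM\simeq S^*M$, and let $\cM$ be the set of its invariant probability measures. Put
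$$A(\infty)=\lim_{T\to\infty}\ \min_{SM}\frac1T\int_0^Ta\circ\varphi^t\,dt=\min_{\mu\in\cM}\int a\,d\mu .$$
The geometric control condition is equivalent to $A(\infty)>0$. The result that we shall improve is Theorem 1.2 of~\cite{Hi}. The finiteness of the sum in it is due to Lebeau~\cite{Le}; see also~\cite{Sj}.

\begin{theo}[\cite{Hi}]\label{old}
Let $0<\gamma<A(\infty)$, and suppose that the line $\Im\tau=\gamma$ contains no eigenfrequency. Then
\begin{equation}\label{exp}
U(t)=\sum_{\tau\in{\rm Spec}(\A),\ \Im\tau<\gamma}e^{it\tau}p_\tau(t)+E(t),\qquad t>0,
\end{equation}
where the sum is finite and $\|E(t)\|_{\cL(L^2,L^2)}\leq Ce^{-\gamma t}$.
\end{theo}

The constant $A(\infty)$ ignores the dispersion of waves along unstable geodesics. Whether the imaginary parts of the eigenfrequencies can accumulate at $A(\infty)$ is one of the questions listed in~\cite[Section 2]{No}.

In negative curvature there are several partial answers. Schenck~\cite{Sc1} obtained a strip whose width is given by a topological pressure, with a loss of more than $n/2$ derivatives. This width is negative when the damping is weak. He deduced in~\cite{Sc2} that if the undamped set satisfies a pressure condition, then sufficiently large multiples of $a$ give exponential decay. For $a$ itself, such a condition was shown to give a region of inverse logarithmic width free of eigenfrequencies; see~\cite{Ri3} and its appendix. Nonnenmacher~\cite{No} obtained a strip wider than $A(\infty)$ under a condition on the least damped trajectories, which in variable curvature also involves the extremal expansion rates of the flow. On Anosov surfaces every damping gives a strip of some positive width, by Jin~\cite{Jin} in constant curvature and by Dyatlov, Jin and Nonnenmacher~\cite{DJN} in general.

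We shall assume that there is a constant $C_0\geq1$ such that every Jacobi field $J$ along a unit speed geodesic, with $J(0)=0$, satisfies
\begin{equation}\label{H}
|J(s)|\leq C_0|J(t)|,\qquad 0\leq s\leq t .
\end{equation}
This holds with $C_0=1$ when $M$ has no focal points, and so whenever the sectional curvature is nonpositive. It also holds when $\varphi^t$ is Anosov; see Section 2.

For $\mu\in\cM$, let $\hks(\mu)$ be the Kolmogorov--Sinai entropy of $\varphi^1$. Let $\chi(\mu)$ be the integral of the sum of the positive Lyapunov exponents, counted with multiplicity. For $0<\kappa\leq1$ we define
\begin{equation}\label{G}
d(\mu)=\tfrac12\chi(\mu)-\hks(\mu),\qquad
G_\kappa(a)=\inf_{\mu\in\cM}\Big(\int a\,d\mu+\kappa\max(d(\mu),0)\Big).
\end{equation}
Thus $G_\kappa(a)\geq A(\infty)$. Our main result is the following.

\begin{theo}\label{main}
Assume \eqref{H}, and let $a$ be any damping. Let $0<\kappa\leq1$, $\sigma=\kappa(n-1)/2$ and $0<\gamma<G_\kappa(a)$. Then there is $C>0$ such that $R(\tau)$ exists and satisfies
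\begin{equation}\label{res}
\|R(\tau)\|_{\cL(L^2,L^2)}\leq C|\tau|^{\sigma-1}\quad\text{for}\quad|\Re\tau|\geq C,\quad-1\leq\Im\tau\leq\gamma .
\end{equation}
If the line $\Im\tau=\gamma$ contains no eigenfrequency, then \eqref{exp} holds with a finite sum, and for each integer $s$,
\begin{equation}\label{rem}
\|E(t)\|_{\cL(H^{s+\sigma-1},H^s)}\leq C_se^{-\gamma t}.
\end{equation}
\end{theo}

\Remark For $n=2,3$ we may take $\kappa=1$ and still have $\sigma\leq1$. Theorem~\ref{old} then holds in the same norm $\cL(L^2,L^2)$, with $G_1(a)$ in place of $A(\infty)$. For $n\geq4$ the same is true with $G_{2/(n-1)}(a)$, and the full width $G_1(a)$ is reached in $\cL(H^{(n-3)/2},L^2)$.

\Remark The width in~\cite{Sc1} is $\min_\mu(\int a\,d\mu+d(\mu))$. So $G_1(a)$ is at least as large as both this number and $A(\infty)$. The point of \eqref{G} is that the positive part is taken inside the infimum.

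\medskip
The next result says when the new strip is strictly wider than the one in Theorem~\ref{old}. We call $\mu\in\cM$ minimizing if $\int a\,d\mu=A(\infty)$.

\begin{theo}\label{strict}
Assume \eqref{H}, and let $0<\kappa\leq1$.
\begin{enumerate}
\item We have $G_\kappa(a)>A(\infty)$ if and only if $\hks(\mu)<\frac12\chi(\mu)$ for every minimizing measure $\mu$.
\item If $\varphi^t$ is Anosov, this condition holds for an open and dense set of dampings in the $C^\infty$ topology.
\end{enumerate}
\end{theo}

\Remark The condition is unchanged when $a$ is multiplied by a positive constant. When geometric control fails, the minimizing measures are those carried by the undamped trajectories, and the condition is the pressure condition of~\cite{Sc2}. Theorem~\ref{main} then gives exponential decay of the energy for data in $\cH^s$, for every $s>0$, however weak the damping is.

\medskip
Formula \eqref{G} makes sense on every compact manifold, so one would like to remove the assumption \eqref{H} altogether. This is impossible, at least when $n\geq3$.

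\begin{theo}\label{counter}
For each $n\geq3$ there are an analytic metric on $\T^n$ and a damping $a$, with $G_\kappa(a)>0$ for all $\kappa\in(0,1]$, such that the estimate
$$\|U(t)f\|_{L^2}\leq Ce^{-\gamma t}\|f\|_{H^s},\qquad t>0,\quad f\in C^\infty,\quad\int f=0,$$
is false for every choice of $\gamma>0$, $s$ and $C$.
\end{theo}

Our last result is a by-product concerning the undamped problem. Let $-h_j^2\Delta u_j=u_j$, with $\|u_j\|_{L^2}=1$ and $h_j\to0$. If $({\rm Op}_{h_j}(b)u_j|u_j)\to\int b\,d\mu$ for all $b\in C_0^\infty(T^*M)$, then $\mu$ belongs to $\cM$ and is called a semiclassical measure.

\begin{theo}\label{entropy}
Assume \eqref{H}. Then every semiclassical measure satisfies $\hks(\mu)\geq\frac12\chi(\mu)$.
\end{theo}

For Anosov manifolds this was conjectured by Anantharaman and Nonnenmacher~\cite{AN}, who proved it in constant curvature. Rivi\`ere proved it for Anosov surfaces and for nonpositively curved surfaces~\cite{Ri1,Ri2}. The bounds in higher dimensions that we know of, \cite{AN,AKN,AS}, involve the largest expansion rate of the flow.

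\Remark We do not claim that $G_1(a)$ is the true edge of the high frequency spectrum. On Anosov surfaces, \cite{DJN} gives a strip also when $G_1(a)=0$. Nor do we decide whether every nonconstant damping on an Anosov manifold admits an expansion beyond $A(\infty)$.

\medskip
The proof of Theorem~\ref{main} consists in multiplying the damping by a complex number $\zeta$. When $\Re\zeta=0$ the evolution is unitary. When $\Re\zeta=1/\theta$, $0<\theta\leq1$, it obeys a pressure estimate for the stronger damping $a/\theta$, of the kind introduced in~\cite{An,NZ,Sc1}. We then interpolate in $\zeta$, as in Stein's theorem~\cite{St}. Interpolation with a unitary endpoint also underlies the entropic uncertainty principle used in~\cite{AN}. Here it is applied to the potential and not to a partition of unity, and this removes the restriction to the Ehrenfest time.

The paper is organized as follows. Section 2 contains the geometric preliminaries. Theorem~\ref{main} is proved in Section 3, and Theorems~\ref{strict}, \ref{counter} and~\ref{entropy} in Sections 4, 5 and 6.

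\section{Preliminaries}

Let us first check \eqref{H} in the Anosov case, where it goes back to Eberlein~\cite{Eb}. It suffices to consider normal Jacobi fields. There are no conjugate points, and the stable bundle is transverse to the vertical one~\cite{Kl,Eb}. So the unstable component of $(0,J'(0))$ has norm at least $c|J'(0)|$, and therefore $|(J,J')(s)|\leq C|(J,J')(t)|$ for $0\leq s\leq t$. For $t\geq1$ we have $|J'(t)|\leq C|J(t)|$, by comparison for the Riccati equation~\cite{Eb}. This gives \eqref{H} for $t\geq1$, and the case $t\leq1$ follows by compactness.

From now on, except in Section 5, we assume \eqref{H}. There are then no conjugate points. If $y$ is a point of the universal cover $\widetilde M$, the function $r=\dist(\cdot,y)$ is therefore smooth away from $y$. We write $X=\nabla r$. The following facts are classical~\cite{Es,FM}, and we include the short proof.

\begin{prop}\label{ricc}
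The Hessian $\nabla^2r$ is bounded on $\{r\geq c\}$ for each $c>0$, uniformly in $y$. There is a continuous function $\psi^u$ on $SM$ such that $\Delta r\geq\psi^u(X)$, and $\int\psi^u\,d\mu=\chi(\mu)$ for all $\mu\in\cM$.
\end{prop}

\begin{proof}
Let $c_w$ be the geodesic with initial unit vector $w$. Let $S_t(w)$ be the Hessian, restricted to $w^\perp$, of the distance in $\widetilde M$ to $c_w(-t)$. For $0<t<t'$, let $D(s)$ be the normal matrix Jacobi field along $c_w$, written in a parallel frame, with $D(-t')=0$ and $D(0)=1$. Then $S_{t'}=D'(0)$, and $\|D(s)\|\leq C_0$ on $[-t',0]$. Since $D(s)\int_{-t}^s(D^TD)^{-1}$ is a Jacobi field vanishing at $-t$, we get
$$0\leq S_t-S_{t'}=\Big(\int_{-t}^0(D^TD)^{-1}ds\Big)^{-1}\leq\frac{C_0^2}t .$$
So $S_t$ decreases uniformly to a continuous limit $S$. The first two assertions follow, with $\psi^u={\rm tr}\,S$.

The graph of $S$ is an invariant Lagrangian bundle, whose Jacobi fields are bounded for negative times. Let $E^+\oplus E^0\oplus E^-$ be the Oseledets splitting according to the sign of the exponents. The graph lies in $E^+\oplus E^0$, and being Lagrangian it contains $E^+$. Its volume growth rate is thus the sum of the positive exponents. This rate is also the Birkhoff average of $\psi^u$.
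\end{proof}

Fix a small $r_0>0$. We call a function or tensor on $\{r\geq r_0/2\}$ {\em tempered} if it and each of its covariant derivatives is $\cO((1+r)^m)$. Here $m$ may depend on the order of the derivative, but the bounds must be uniform in $y$ and in all other parameters, including the time $t$. We also put
$$\Sigma=\{(t,x):\ t\geq0,\ \ t+r_0\leq r(x)\leq t+2r_0\}.$$

\begin{prop}\label{temp}
\begin{enumerate}
\item The function $r$ is tempered.
\item If $q$ is tempered, $XQ=q$, and $Q=0$ on $\{r=r_0/2\}$, then $Q$ is tempered.
\item Let $f$ be tempered and supported in $\Sigma$, and let $w|_{t=0}$ be tempered and supported in $\{r_0\leq r\leq2r_0\}$. Then $(\partial_t+X)w=f$ has a tempered solution supported in $\Sigma$ with these initial data.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Psi_s$ be the flow of $X$. The differential of $\Psi_{-s}$ preserves $X$, and it maps $J(r)$ to $J(r-s)$ for each normal Jacobi field vanishing at $y$. Its norm is therefore at most $C_0$. For a covariant $k$-tensor $T$ we have $\partial_s\Psi_{-s}^*T=-\Psi_{-s}^*L_XT$, where $L_X$ is the Lie derivative. Hence
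\begin{equation}\label{lie}
|T(x)|\leq C_0^k\Big(|T(\Psi_{-s}x)|+\int_0^s|L_XT(\Psi_{-s'}x)|\,ds'\Big).
\end{equation}

The tensors $\nabla r$ and $\nabla^2r$ are bounded. For $k\geq3$, apply $\frac12\nabla^k$ to the equation $|\nabla r|^2=1$. Up to the order of the indices, the terms containing a derivative of $r$ of order at least $k$ are $\nabla_X\nabla^kr$ and the $k$ terms in which $\nabla X$ is inserted in one slot of $\nabla^kr$. Their sum is $L_X\nabla^kr$. Reordering the indices produces curvature terms with at most $k-1$ derivatives on each factor $r$. So $L_X\nabla^kr$ is a polynomial in $\nabla r,\dots,\nabla^{k-1}r$ with bounded coefficients. The first assertion follows by induction from \eqref{lie}, with $s=r(x)-r_0/2$.

For any function $w$, the difference $L_X\nabla^kw-\nabla^k(Xw)$ is a linear expression in $\nabla w,\dots,\nabla^{k-1}w$, whose coefficients we now know to be tempered. The second assertion follows by the same induction. For the third, we use \eqref{lie} along the curves $s\mapsto(t-s,\Psi_{-s}x)$, $0\leq s\leq t$, with $\partial_t+L_X$ in place of $L_X$. The function $r-t$ is constant on these curves, which gives the statement about the support.
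\end{proof}

Finally we recall some thermodynamic formalism. The entropy is affine and bounded on $\cM$, and it is upper semicontinuous because the flow is smooth~\cite{Ne}. By Proposition~\ref{ricc}, the function $d$ is therefore affine, bounded and lower semicontinuous. For real $b\in C(SM)$, put
$$\Gamma(b)=\min_{\mu\in\cM}\Big(\int b\,d\mu+d(\mu)\Big).$$
By the variational principle~\cite[Chapter 9]{Wa}, $-\Gamma(b)$ is the topological pressure of $-b-\psi^u/2$. So for each $\eps>0$ there is $C$ such that, for all $t\geq0$ and all $(t,r_0)$-separated sets $F\subset SM$,
\begin{equation}\label{press}
\sum_{v\in F}\exp\Big(-\int_0^t\big(b+\tfrac12\psi^u\big)(\varphi^sv)\,ds\Big)\leq Ce^{-t(\Gamma(b)-\eps)} .
\end{equation}
The involution $v\mapsto-v$ acts on $\cM$ and preserves $d$. Hence $\Gamma(\check b)=\Gamma(b)$, where $\check b(v)=b(-v)$.

The function $\int a\,d\mu+\theta d(\mu)$ on $\cM\times[0,\kappa]$ is affine in each variable and lower semicontinuous in $\mu$. Its minimum over $\mu$ is continuous in $\theta$. The minimax theorem therefore gives
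\begin{equation}\label{minimax}
G_\kappa(a)=\max_{0\leq\theta\leq\kappa}\ \min_{\mu\in\cM}\Big(\int a\,d\mu+\theta d(\mu)\Big)=\sup_{0<\theta\leq\kappa}\theta\,\Gamma(a/\theta).
\end{equation}
Neither \eqref{G} nor \eqref{minimax} requires a sign condition on $a$.

\section{Proof of Theorem 1.2}

We use the semiclassical calculus as in~\cite{Zw}. Norms without a subscript are taken in $L^2$ or in $\cL(L^2,L^2)$.

Let $b\in S^0(T^*M)$ be real and independent of $h$. Let $B={\rm Op}_h(b)$ be a selfadjoint quantization, which we take to be multiplication by $b$ when $b$ is a function on $M$. Let $V$ vary in a bounded subset of $C^\infty(M;\R)$. For $\zeta\in\mathbf C$ and a fixed $L>0$, put
$$H_0=\frac{-h^2\Delta-1}{2h},\qquad H(\zeta)=H_0+hV+i\zeta B,\qquad\Pi=1_{[-L,L]}(H_0).$$
The group $e^{itH(\zeta)}$ is an entire function of $\zeta$, and
\begin{equation}\label{triv}
\|e^{itH(\zeta)}\|\leq e^{t|\Re\zeta|\,\|B\|},\qquad t\geq0 .
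\end{equation}

We begin with the pressure estimate. In negative curvature it is close to the main estimate of~\cite{Sc1}. We prove it by a WKB construction on $\widetilde M$, in the spirit of B\'erard~\cite{Be}. Proposition~\ref{temp} makes the construction valid up to any multiple of $\log(1/h)$.

\begin{prop}\label{wkb}
Let $\beta,R,K,\eps>0$. There is $C>0$ such that for small $h$,
$$\|e^{itH(\zeta)}\Pi\|\leq Ch^{-(n-1)/2}e^{-t(\Gamma(\beta b)-\eps)}$$
whenever $\Re\zeta=\beta$, $|\Im\zeta|\leq R$ and $0\leq t\leq K\log(1/h)$.
\end{prop}

\begin{proof}
On this time interval, both the bound in \eqref{triv} and the reciprocal of the asserted bound are at most a fixed power of $1/h$. Errors $\cO(h^\infty)$, in the data or in $B$, may therefore be ignored.

Choose $r_0$ so that $10r_0$ is less than the injectivity radius and $2r_0(L+1)<1$. Let $\rho\in\mathcal S(\R)$ be nonzero, with $0\leq\hat\rho\in C_0^\infty((r_0,2r_0))$. Then $\Re\rho>0$ on $[-L-1,L+1]$. For small $h$, the spectral theorem gives $\Pi=\rho(\sqrt{-\Delta}-1/h)Z$ with $\|Z\|\leq C$. By the short time parametrix for the wave group (\cite[Lemma 5.1.3]{So}, see also~\cite{BGT}), the kernel of $\rho(\sqrt{-\Delta}-1/h)$ is
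$$h^{-(n-1)/2}u_y(x)+\cO(h^\infty),\qquad u_y(x)=e^{-i\dist(x,y)/h}\alpha(x,y;h).$$
Here $\alpha$ is bounded in $C^\infty(M\times M)$ and supported where $r_0\leq\dist(x,y)\leq2r_0$. By Minkowski's inequality, it suffices to show that, uniformly in $y$,
\begin{equation}\label{goal}
\|e^{itH(\zeta)}u_y\|\leq Ce^{-t(\Gamma(\beta b)-\eps)} .
\end{equation}

We may assume that the kernel of $B$ is supported within distance $r_0/4$ of the diagonal. Then $H(\zeta)$ lifts to $\widetilde M$, and summation over the fibres of $\widetilde M\to M$ intertwines the lift with $H(\zeta)$. Choose a lift of $y$, and regard $u_y=e^{-ir/h}\alpha$ as a function supported near it.

For $v$ supported in $\{r\geq r_0\}$, the usual formula for the action of a pseudodifferential operator on a WKB state reads
$$e^{ir/h}B(e^{-ir/h}v)=b(x,-dr)v+\sum_{1\leq l<N}h^lB_lv+h^NR_Nv .$$
The $B_l$ are differential operators whose coefficients are polynomial in the derivatives of $r$ and in the derivatives of the symbol at $(x,-dr)$. The remainder $R_Nv(x)$ is bounded by finitely many derivatives of $v$ near $x$, times a polynomial in finitely many derivatives of $r$ near $x$. By Proposition~\ref{temp}, the $B_l$ have tempered coefficients and
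$$|R_Nv(x)|\leq C_N(1+r)^{m_N}\|v\|_{C^{m_N}(\{\dist(\cdot,x)\leq r_0\})} .$$
We also have
$$e^{ir/h}H_0(e^{-ir/h}v)=iXv+\tfrac i2(\Delta r)v-\tfrac h2\Delta v .$$
Define the tempered function $Q$ by
$$XQ=\tfrac12\Delta r+\zeta b(x,-dr),\qquad Q=0\ \text{ on }\{r=r_0/2\}.$$
The right hand side is bounded, so $|Q|\leq Cr$. As a formal series in $h$,
$$e^{ir/h+Q}\,(\partial_t-iH(\zeta))\,e^{-ir/h-Q}=\partial_t+X-\sum_{l\geq1}h^lD_l .$$
The $D_l$ are differential operators in $x$. Their coefficients are tempered, since only derivatives of $Q$ enter them.

We now solve the transport equations
$$(\partial_t+X)w_j=\sum_{l=1}^jD_lw_{j-l},\qquad w_0|_{t=0}=e^Q\alpha,\qquad w_j|_{t=0}=0\quad(j\geq1).$$
By Proposition~\ref{temp}, the $w_j$ are tempered and supported in $\Sigma$. The function
$$\tilde u=e^{-ir/h-Q}\sum_{j<N}h^jw_j$$
equals $u_y$ at $t=0$. The error $(\partial_t-iH(\zeta))\tilde u$ is supported in $\{r\leq t+3r_0\}$, and is bounded there by $C_Nh^N(1+t)^{m_N}e^{C_1t}$, with a new $m_N$. It is essential that $C_1$ does not depend on $N$.

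Increasing $C_1$, we may assume that this ball contains $\cO(e^{C_1t})$ points of each fibre, and that the bound in \eqref{triv} is at most $e^{C_1t}$. Let $u$ be the sum of $\tilde u$ over the fibres. Duhamel's formula gives
$$\|e^{itH(\zeta)}u_y-u(t)\|=\cO(h^{N-3C_1K-1}).$$
We fix $N$ so large that this is smaller than the right hand side of \eqref{goal}.

It remains to estimate $u(t,x)$. Let $\tilde x$ be a lift of $x$ with $(t,\tilde x)\in\Sigma$, and let $v\in S_yM$ be the initial vector of the geodesic from $y$ to $\tilde x$. Since $\Delta r\geq\psi^u(X)$, we have
$$|\tilde u(t,\tilde x)|\leq C(1+t)^m\exp\Big(-\int_0^t\big(\beta\check b+\tfrac12\psi^u\big)(\varphi^sv)\,ds\Big).$$
The vectors $v$ belonging to different lifts are $(t,r_0)$-separated. Indeed, if two of the geodesics stay $r_0$-close in $M$ during $[0,t]$, then they do so in $\widetilde M$. The two lifts of $x$ are then at distance at most $5r_0$, so they coincide. We sum using \eqref{press}, with $\eps/2$ in place of $\eps$, and obtain $|u(t,x)|\leq Ce^{-t(\Gamma(\beta b)-\eps)}$. This proves \eqref{goal}.
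\end{proof}

We now come to the interpolation step.

\begin{prop}\label{interp}
Let $0<\theta\leq1$ and $K,\eps>0$. There is $C>0$ such that for small $h$,
$$\|e^{itH(1)}\Pi\|\leq Ch^{-\theta(n-1)/2}e^{-t(\theta\Gamma(b/\theta)-\eps)},\qquad0\leq t\leq K\log(1/h).$$
\end{prop}

\begin{proof}
Write $\Gamma=\Gamma(b/\theta)$ and $\eta=\eps\theta^2/2$. Consider the holomorphic function
$$\Phi(\zeta)=e^{\eta t(\zeta-1)^2}\big(h^{(n-1)/2}e^{t\Gamma}\big)^{\theta\zeta}\,e^{itH(\zeta)}\Pi$$
on the rectangle $0\leq\Re\zeta\leq1/\theta$, $|\Im\zeta|\leq R$. In this rectangle, $\Re(\zeta-1)^2\leq\theta^{-2}-(\Im\zeta)^2$.

On the horizontal sides, \eqref{triv} gives
$$\|\Phi\|\leq\exp\big(t(\eps/2-\eta R^2+|\Gamma|+\|B\|/\theta)\big).$$
We fix $R$, independently of $h$ and $t$, so that this is at most $1$. On the side $\Re\zeta=0$ the group is unitary, so $\|\Phi\|\leq e^{\eps t/2}$. On the side $\Re\zeta=1/\theta$, Proposition~\ref{wkb} with $\eps/2$ in place of $\eps$ gives $\|\Phi\|\leq Ce^{\eps t}$. By the maximum principle $\|\Phi(1)\|\leq Ce^{\eps t}$, which is the assertion.
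\end{proof}

\begin{prop}\label{resolv}
Let $a\in C^\infty(M;\R)$, and let $I$ be a compact subset of $(-\infty,G_\kappa(a))$. If $\Im\tau\in I$ and $|\Re\tau|$ is large, then $P(\tau)$ is invertible and $\|R(\tau)\|\leq C|\tau|^{\sigma-1}$, where $\sigma=\kappa(n-1)/2$.
\end{prop}

\begin{proof}
By complex conjugation we may assume that $\tau=1/h+i\omega$, with $h>0$ and $\omega\in I$. Then
$$P(\tau)=\frac2h\,T,\qquad T=H(1)-i\omega,$$
where $b=a$ and $V=\omega^2/2-\omega a$. Choose $L$ such that $\|T-H_0\|\leq L-1$ for all $h\leq1$ and $\omega\in I$. By \eqref{minimax}, there are $\theta\in(0,\kappa]$ and $\eps>0$ with $\theta\Gamma(a/\theta)\geq\max I+2\eps$. Proposition~\ref{interp} gives
\begin{equation}\label{dec}
\|e^{itT}\Pi\|\leq Ch^{-\sigma}e^{-\eps t},\qquad0\leq t\leq t_0:=\frac{\sigma+1}{\eps}\log\frac1h .
\end{equation}

Let $\Pi'=1-\Pi$. On the range of $\Pi'$ we have $|H_0|\geq L$, so $\Pi'T\Pi'$ has an inverse there, of norm at most $1$. Given $f\in L^2$, put
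$$u_1=(\Pi'T\Pi')^{-1}\Pi'f,\qquad g=f-Tu_1,\qquad u_2=-i\int_0^{t_0}e^{itT}g\,dt .$$
Then $g=\Pi(f-(T-H_0)u_1)$, so that $g=\Pi g$ and $\|g\|\leq L\|f\|$. Moreover
$$T(u_1+u_2)=f-e^{it_0T}g .$$
By \eqref{dec}, $\|u_1+u_2\|\leq Ch^{-\sigma}\|f\|$ and $\|e^{it_0T}g\|\leq Ch\|f\|$. For small $h$, a Neumann series gives a right inverse of $T$ of norm $\cO(h^{-\sigma})$. Since $T:H^2\to L^2$ has index zero, this is its inverse.
\end{proof}

This proves \eqref{res}, and hence the finiteness of the sum in \eqref{exp}.

\Remark Complex conjugation changes $(a,\tau)$ into $(-a,\bar\tau)$ in $P(\tau)$. So Proposition~\ref{resolv} also bounds the upper edge of the spectrum. As $|\tau|\to\infty$ along the eigenfrequencies,
$$\limsup\Im\tau\leq-G_1(-a)=\max_{\mu\in\cM}\Big(\int a\,d\mu-\max(d(\mu),0)\Big).$$

To prove \eqref{rem}, we use the time cutoff argument of Morawetz, as in~\cite[Section 3]{Hi} and~\cite{Sc1}. We have
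$$(\tau-\A)^{-1}=\begin{pmatrix}\tau^{-1}(1+R(\tau)\Delta)&-R(\tau)\\R(\tau)\Delta&-\tau R(\tau)\end{pmatrix}.$$
Let $\tau$ lie in the region of \eqref{res}. The elliptic estimate $\|u\|_{H^1}\leq C(\|P(\tau)u\|_{H^{-1}}+|\tau|\|u\|)$ shows that $R(\tau)=\cO(|\tau|^\sigma):L^2\to H^1$. By transposition the same bound holds from $H^{-1}$ to $L^2$. The elliptic estimate then gives $R(\tau)=\cO(|\tau|^{\sigma+1}):H^{-1}\to H^1$. Hence, in this region,
\begin{equation}\label{resA}
\|(\tau-\A)^{-1}\|_{\cL(\cH^0,\cH^0)}\leq C|\tau|^\sigma .
\end{equation}

Let $\Pi_\gamma$ be the sum of the spectral projections of $\A$ at the eigenfrequencies with $\Im\tau<\gamma$. It is smoothing and of finite rank. Let $x$ be a smooth vector with $\Pi_\gamma x=0$. Take $\psi\in C^\infty(\R)$ with $\psi=0$ for $t\leq0$ and $\psi=1$ for $t\geq1$, and put
$$w(t)=\psi(t)e^{it\A}x,\qquad g(t)=(D_t-\A)w(t)=-i\psi'(t)e^{it\A}x .$$
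For $\Im\tau<0$, the Fourier transforms in $t$ satisfy $\hat w(\tau)=(\tau-\A)^{-1}\hat g(\tau)$. The function $\hat g$ is entire, decreases rapidly in horizontal strips, and takes values in the kernel of $\Pi_\gamma$. So $\hat w$ extends holomorphically up to the line $\Im\tau=\gamma$. By \eqref{resA}, we may move the contour in the inversion formula to this line. Plancherel's theorem then gives
$$\|e^{\gamma t}w\|_{L^2(\R;\cH^0)}\leq C\|e^{\gamma t}g\|_{H^\sigma(\R;\cH^0)}\leq C\|x\|_{\cH^\sigma}.$$
For the last inequality, note that $x\mapsto e^{\gamma t}\psi'(t)e^{it\A}x$ is bounded from $\cH^j$ to $H^j(\R;\cH^0)$ for each integer $j\geq0$, and interpolate.

For $t\geq2$ we have $\|w(t)\|_{\cH^0}^2\leq C\int_{t-1}^t\|w(s)\|^2_{\cH^0}\,ds$. By density it follows that
$$\|e^{it\A}(1-\Pi_\gamma)\|_{\cL(\cH^\sigma,\cH^0)}\leq Ce^{-\gamma t},\qquad t\geq0 .$$
The operator $\A+i:\cH^{p+1}\to\cH^p$ is an isomorphism for every real $p$, and it commutes with $e^{it\A}(1-\Pi_\gamma)$. So the same bound holds in $\cL(\cH^{s+\sigma-1},\cH^{s-1})$ for each integer $s$. As $E(t)f$ is the first component of $e^{it\A}(1-\Pi_\gamma)(0,f)$, we obtain \eqref{rem}. Theorem~\ref{main} is proved.

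\section{Proof of Theorem 1.3}

The function minimized in \eqref{G} is lower semicontinuous on the compact set $\cM$, so its infimum is attained. The infimum equals $A(\infty)$ exactly when some minimizing measure has $d(\mu)\leq0$. This proves the first part. Both $G_\kappa(a)$ and $A(\infty)$ are Lipschitz functions of $a$ in the uniform norm, so the condition is open.

Suppose now that the flow is Anosov, so that $\chi\geq\chi_0>0$ on $\cM$. Given $a$ and $k$, we shall find $0\leq\phi\in C^\infty(M)$, arbitrarily small in $C^k$, such that all minimizing measures of $a+\phi$ have entropy less than $\chi_0/2$. We adapt an argument of Morris~\cite{Mo} to smooth perturbations which depend only on the base point.

We use the following theorem of Bressaud and Quas~\cite{BQ}. For a H\"older function on a subshift of finite type, the least average over periodic orbits of period at most $p$ exceeds the least average over invariant measures by $\cO(p^{-m})$, for every $m$. We apply it in Bowen's coding of the flow~\cite{Bo2}, to the integral of $a-A(\infty)$ between consecutive returns. For each $m$ and all large $p$, we obtain a closed geodesic $c$ of length at most $p$ on which the mean of $a$ is at most $A(\infty)+p^{-m}$.

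Let $q>2$ be a large integer, and put $\delta=p^{-q}$ and $m=q(k+1)+1$. Choose a smooth $\phi\geq0$ which vanishes on $c$, equals $\delta^{k+1}$ outside the $\delta$-neighbourhood $c_\delta\subset M$ of $c$, and satisfies $\|\phi\|_{C^k}=\cO(\delta)$. Let $\mu$ be minimizing for $a+\phi$. Comparison with the measure on $c$ gives $\int\phi\,d\mu\leq p^{-m}$. So the vectors based outside $c_\delta$ have measure at most $1/p$.

Let $r_0$ be small compared with the injectivity radius. Let $Y$ be the set of $v\in SM$ whose geodesic spends at least half of the time interval $[0,r_0]$ in $c_\delta$. By invariance, $\mu(Y)\geq1-2/p$. Cut $c$ into $\cO(p)$ arcs of length at most $r_0$. If $v\in Y$, then its geodesic is $\delta$-close to one and the same arc at two times in $[0,r_0]$ which differ by at least $1/(Cp)$. Hence $v$ lies within $Cp\delta$ of one of the two periodic orbits in $SM$ over $c$.

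Take $\Lambda>0$ with $\|d\varphi^t\|\leq Ce^{\Lambda t}$ for $t\geq0$, and put
$$T=\Big\lfloor\frac{q-2}{\Lambda}\log p\Big\rfloor,\qquad\dist_T(v,v')=\max_{0\leq t\leq T}\dist(\varphi^tv,\varphi^tv').$$
Then $e^{\Lambda T}p\delta\leq1/p$. Choosing points with spacing $1/p$ on the two orbits, we partition $Y$ into $\cO(p^2)$ sets of $\dist_T$-diameter $\cO(1/p)$. For a fixed $\eps_0>0$, we partition the complement of $Y$ into $\cO(e^{CT})$ sets of $\dist_T$-diameter at most $\eps_0$.

If $\eps_0$ is small, the points which stay $\eps_0$-close to a given trajectory for all times lie on a short arc of it. So $\varphi^T$ is entropy expansive at scale $\eps_0$ for the metric $\dist_T$. By~\cite[Theorem 3.5]{Bo1}, its entropy with respect to $\mu$ is at most the Shannon entropy of any finite partition of $\dist_T$-diameter at most $\eps_0$. For large $p$ we get
$$T\hks(\mu)\leq\log2+\log(Cp^2)+\frac{CT}p,\qquad\text{so}\qquad\hks(\mu)\leq\frac{2\Lambda}{q-2}+o(1)$$
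as $p\to\infty$, uniformly in $\mu$. Taking first $q$ and then $p$ large completes the proof.

\section{Proof of Theorem 1.4}

As in the example of Burq and Christianson~\cite{BC}, we use hyperbolic trajectories whose stable and unstable manifolds coincide. We add a slow drift, which carries the neighbouring trajectories into the damping region.

On $\T^n=\T_x\times\T_y\times\T_z^{n-2}$, where $\T=\R/2\pi\mathbf Z$, let $(\xi,\eta,\nu)$ be the dual variables. Take the metric whose dual quadratic form is
$$\xi^2+F(x)I+|\nu|^2,\qquad I=\eta^2+W(y)|\nu|^2,$$
where $F(x)=2+\sin x$ and $W(y)=(\cos y-1)/12$. It is positive definite, since $1+FW\geq1/2$. Let $a=a(x)\geq0$ be smooth, with zero set $[-1,1]$.

We first show that $G_\kappa(a)>0$. The functions $\nu$, $I$ and $\xi^2+IF(x)$ are conserved, so they are constant on the support of an ergodic measure $\mu$. There are two cases.

Suppose that $I=\xi=0$ on the support. Then $x$ is constant, $|\nu|=1$, and $(y,\eta)$ lies on the separatrix $\eta^2+W(y)=0$. By recurrence $y=\eta=0$. The motion is then linear in $z$, so $\hks(\mu)=0$. The linearized motion in $(y,\eta)$ is hyperbolic, uniformly in $x$. Hence $d(\mu)\geq c>0$.

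For all other ergodic measures we claim that $\int a\,d\mu\geq c>0$. The image of $\mu$ in the variables $(x,\xi)$ is invariant under the Hamilton flow of $\xi^2+IF(x)$. The scaling $(\xi,I)\mapsto(s\xi,s^2I)$ only changes the speed of this flow, so we may normalize $\max(|I|,\max\xi^2)=1$ on the support. If the claim were false, a weak limit would give a compactly supported invariant probability measure for some $\xi^2+IF(x)$, carried by $\{|x|\leq1\}$. If $I\neq0$ this is impossible, because $\dot\xi=-I\cos x$ has a fixed sign there. If $I=0$, then $\xi^2=1$ on the support, so $x$ moves at constant nonzero speed. This is also impossible.

Now let $\mu\in\cM$, and let $\vartheta$ be the total mass of its ergodic components of the second kind. Then $\int a\,d\mu\geq c\vartheta$ and $d(\mu)\geq c(1-\vartheta)-C\vartheta$. It follows that $G_\kappa(a)>0$.

We next construct slowly decaying waves. After conjugation by the square root of the Riemannian density, which is independent of $z$, the operator $-\Delta$ becomes
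$$D_x^2+F(x)\big(D_y^2+W(y)|D_z|^2\big)+|D_z|^2+W_0(x,y),$$
with $W_0$ smooth. Let $0\neq\psi\in C_0^\infty((-1,1))$, and let $k$ be a large integer. Testing on $\psi(k^{1/2}y)$ shows that the selfadjoint operator $D_y^2+k^2W$ has an eigenvalue $I_k=\cO(k)$. Let $e_k(y)$ be a corresponding eigenfunction. Let $f_k$ be the $L^2$-normalized function which corresponds under the conjugation to a multiple of
$$\psi(k^{1/3}x)\,e_k(y)\,e^{ikz_1}.$$
With $\lambda=(k^2+F(0)I_k)^{1/2}=k+\cO(1)$, we have
$$\|(-\Delta-\lambda^2)f_k\|=\cO(k^{2/3}),\qquad af_k=0,\qquad\int f_k=0,$$
and each Sobolev norm of $f_k$ grows at most polynomially in $k$.

The function $v(t)=U(t)f_k-i\lambda^{-1}\sin(\lambda t)f_k$ has zero Cauchy data. It solves \eqref{dwe} with a right hand side which is $\cO(k^{-1/3})$ in $L^2$. The energy inequality gives $\|\nabla v(t)\|\leq Ctk^{-1/3}$. Since $D_{z_1}v=kv$, we get $\|v(t)\|\leq Ctk^{-4/3}$.

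Take $t_k=c_1k^{1/3}+\cO(1)$ with $\sin(\lambda t_k)=1$, where $c_1>0$ is small. Then $\|U(t_k)f_k\|\geq1/(2k)$ for large $k$. On the other hand, $e^{-\gamma t_k}\|f_k\|_{H^s}=\cO(k^{-\infty})$ for every $\gamma>0$ and every $s$. This proves Theorem~\ref{counter}.

\section{Proof of Theorem 1.5}

We differentiate the interpolation inequality at its unitary endpoint. Take a real $b\in C_0^\infty(T^*M)$, and put $V=0$, $h=h_j$ and $u=u_j$. Then $H_0u=0$ and $\Pi u=u$. Let $t=K\log(1/h)$. By Duhamel's formula, the entire function $f(\zeta)=(e^{itH(\zeta)}u|u)$ satisfies
$$f(0)=1,\qquad f'(0)=-t(Bu|u).$$
Given $\eps>0$, consider on the rectangle $0\leq\Re\zeta\leq1$, $|\Im\zeta|\leq R$ the function
$$\Phi(\zeta)=f(\zeta)\,e^{\eps t\zeta^2}Z^{-\zeta},\qquad Z=Ch^{-(n-1)/2}e^{-t(\Gamma(b)-2\eps)},\quad C\geq1 .$$
By \eqref{triv}, $|\Phi|\leq1$ on the side $\Re\zeta=0$. The same holds on the horizontal sides if we fix $R$ with $\eps R^2\geq\eps+\sup_h\|B\|+|\Gamma(b)|$. By Proposition~\ref{wkb}, we can then choose $C$ so that $|\Phi|\leq1$ on the side $\Re\zeta=1$.

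Thus $|\Phi|\leq1=\Phi(0)$ in the rectangle, and so $\Re\Phi'(0)\leq0$. This means that $-t(Bu|u)\leq\log Z$. Dividing by $t$ and letting $j\to\infty$, we get
$$\Gamma(b)-\int b\,d\mu\leq2\eps+\frac{n-1}{2K}.$$
Here $\eps$ and $K$ are arbitrary. By density, $\Gamma(b)\leq\int b\,d\mu$ for all real $b\in C(SM)$. Since $d$ is affine and lower semicontinuous, Legendre duality (see~\cite[Theorem 9.12]{Wa}) gives
$$d(\mu)=\sup_b\Big(\Gamma(b)-\int b\,d\mu\Big)\leq0 .$$
This proves Theorem~\ref{entropy}.

\end{document}
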